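\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\bY}{\bar{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sel}{Sel}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
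\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Eisenstein Hecke algebras are weakly Gorenstein for almost all twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wake proved that an Eisenstein component of Hida's Hecke algebra is weakly Gorenstein exactly when weak forms of conjectures of Sharifi and Greenberg are true. We show, unconditionally, that all three statements are true for $100\%$ of the twists of the nebentypus by characters of order $p$. For every untwisted nebentypus, we sharpen his equivalence by computing the ideal of the non-Gorenstein locus up to integral closure.
\end{abstract}

\maketitle

\section{Introduction}

An Eisenstein component of Hida's Hecke algebra can fail to be Gorenstein \cite{W1}. Wake \cite[Conjecture 1.2]{W2} conjectured that it is nevertheless Gorenstein at each height one prime where the Eisenstein family meets a cuspidal family. His main theorem translates this into Iwasawa theory. The purpose of this paper is to prove the conjecture for almost all members of a family of twists, and to make the translation more precise.

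\subsubsection{Notation}
Let $p\ge5$ be a prime, $p\nmid N$, and let $\theta$ be an even character of conductor $Np$. Put $\chi=\omega^{-1}\theta$, with $\omega$ the Teichm\"uller character. Call $\theta$ \emph{admissible} if, residually, $\chi$ is non-trivial on a decomposition group $G_p$ and $\theta\neq\omega^2$. The characters of \cite{W2} are the admissible ones with $p\nmid\varphi(N)$.

Let $\Lambda$ be the $\theta$-part of the Iwasawa algebra of $\Q_\infty=\Q(\zeta_{Np^\infty})$. Let $X$ be the unramified Iwasawa module of $\Q_\infty$, and $\xi_\chi\in\Lambda$ a characteristic power series of $X_\chi(1)$. Let $\fH\to\h$ be the $\theta$-Eisenstein components of the ordinary modular and cuspidal Hecke algebras. Their Eisenstein ideals are $\I$ and $I$, and $I_\fH\subset\fH$ is the preimage of $I$. They act on the $\Lambda$-adic cohomology groups $\tH\supset H$ of the open and closed modular curves. If $p\mid\varphi(N)$, we take these rings and groups modulo $p$-torsion.

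The ring $\fH$ (resp.\ $\h$) is \emph{weakly Gorenstein} if its localizations at the height one primes containing $I_\fH$ (resp.\ $I$) are Gorenstein. Sharifi's map is $\Upsilon\colon X_\chi(1)\to H^-/IH^-$. Its cokernel is described, for any $N$, in Section \ref{rep}.

\subsection{Statement of results}
Consider the conditions
\begin{enumerate}
\item $\fH$ is weakly Gorenstein;
\item $\coker(\Upsilon)$ is finite;
\item $X_\theta/\xi_\chi X_\theta$ is finite.
\end{enumerate}
For $p\nmid\varphi(N)$, \cite[Theorem 1.3]{W2} says that (1) is equivalent to (2) and (3) together.

\subsubsection{Almost all twists}
Let $\Psi(Z)$ be the set of Dirichlet characters of order $p$ whose conductor is at most $Z$ and prime to $Np$. It has $\asymp Z$ elements, and twisting by them preserves admissibility.

\begin{thm}\label{main}
Let $\theta$ be admissible, with $p\nmid\varphi(N)$. For all but $O(Z/(\log\log Z)^{1/200})$ characters $\psi\in\Psi(Z)$, conditions (1), (2) and (3) hold for $\theta\psi$. For these $\psi$, the ring $\h$ is weakly Gorenstein too, and $\fH_\p$ has embedding dimension at most $2$ for every height one prime $\p\supset I_\fH$.
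\end{thm}

The main input is Greenberg's conjecture for these twists.

\begin{thm}\label{green}
Let $p$ be odd, and let $\theta\ne1$ be an even character of order prime to $p$ and conductor $N$ or $Np$, with $\theta|_{G_p}\neq\omega|_{G_p}$. Then $X_{\theta\psi}$ is finite for all but $O(Z/(\log\log Z)^{1/200})$ characters $\psi\in\Psi(Z)$.
\end{thm}

\begin{rem}
Nothing is assumed about the class groups of $\theta$ itself. The theorems do not come from $p$-adic $L$-functions being units. By Lemma \ref{basis} and Kummer duality, the degrees of both $\xi_{\chi\psi}$ and $\xi_{(\chi\psi)^{-1}}$ tend to infinity for almost all $\psi$.
\end{rem}

\begin{rem}
We do not prove Wake's conjecture for every character. Also, the tame level of $\theta\psi$ has prime factors congruent to $1$ modulo $p$. So we cannot quote the criteria of \cite{W2,WWE1} for the twists, and we prove what we need in Proposition \ref{plane}.
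\end{rem}

\subsubsection{The non-Gorenstein locus}
Let $\fH^\vee=\Hom_\Lambda(\fH,\Lambda)$, and let $\ft\subset\fH$ be the sum of the images of all $\fH$-linear maps $\fH^\vee\to\fH$. For any prime $\p$, the ring $\fH_\p$ fails to be Gorenstein exactly when $\p\supset\ft$.

\begin{thm}\label{trace}
Let $\theta$ be admissible, with $p\nmid\varphi(N)$. Let $\mathfrak f$ be the Fitting ideal of $X_\theta/\xi_\chi X_\theta$ over $\Lambda/\xi_\chi=\fH/I_\fH$, and let $\overline{\mathfrak f}$ be its integral closure. Then $\ft\supset I_\fH$ and
\[
\mathfrak f\subset\ft/I_\fH\subset\overline{\mathfrak f},
\]
with equality on the left if $\h$ is Gorenstein. Moreover,
\[
H^-/\I\tH^-=(H^-/IH^-)\otimes_\Lambda\Lambda/\Fitt_\Lambda(X_\theta).
\]
\end{thm}

The last module is the obstruction module $H^-/I\tH^-_{\rm DM}$ of \cite{W2}, which surjects onto $\coker(\Upsilon)$. Thus $\Fitt_\Lambda(X_\theta)$ annihilates $\coker(\Upsilon)$. Wake's theorem follows by taking supports.

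\subsection{Relation to known results}
For $p\nmid\varphi(N)$, Wake and Wang-Erickson proved that (3) implies (1) and (2), and that Greenberg's conjecture forces plane singularities \cite{WWE1}. They also proved that $\fH$ is Gorenstein if $X_\theta=0$ \cite{WWE2}. Theorem \ref{trace} refines these Gorenstein criteria to a comparison of ideals. Ohta \cite{O2} proved that $\Upsilon$ is an isomorphism under additional hypotheses. For non-admissible $\theta$, condition (1) can fail \cite{BDP}. None of these results proves (1) without information about class groups. For Greenberg's conjecture in degree $p$, special infinite families are known; see Ozaki--Saito \cite{OS} and the references there.

Proposition \ref{plane} follows ideas of Kurihara \cite{Ku}, Harder--Pink \cite{HP} and \cite{BC,WWE1}. For Theorem \ref{green}, we bound the expected number of approximate maps from the Iwasawa module onto a lattice. To first order this is a moment computation in the tradition of \cite{FoK}. For higher congruences we take alternating sums over cubes of twists. That idea is due to Smith \cite{Sm}, and Koymans--Pagano \cite{KP} developed it for cyclic fields of odd prime degree.

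\subsection{Conventions}
We write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. For a finite module $M$, put $M^\vee=\Hom(M,\Q/\Z)$ and $M^*=M^\vee(1)$. Put $\mathbf e(x)=e^{2\pi ix}$. We use Poitou--Tate duality and the Greenberg--Wiles formula \cite[Chapter VIII]{NSW}. If $M$ and $M^*$ have no global invariants, the latter says that the orders of a Selmer group and its dual have ratio $\prod_{v\le\infty}|L_v|/|H^0(G_v,M)|$, where the $L_v$ are the local conditions. Implied constants depend only on $p$ and $\theta$, and $Z$ is large.

\section{Hecke algebras and class groups}

\subsection{The Galois representation}\label{rep}
Let $\theta$ be admissible and $S=\{\ell\mid Np\}$. Let $\Theta\colon G_\Q\to\Lambda^\times$ be the tautological character, $\kappa$ the cyclotomic character, and $\delta=\kappa\Theta^{-1}$. As $\theta$ is primitive, $\fH$ and $\h$ are reduced. Let $Q$ be the total ring of fractions of $\h$. Ohta's Eichler--Shimura theorems (\cite{O1}, \cite[\S1.7, \S6.3]{FK}) give
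\begin{equation}\label{ES}
\tH^+=H^+\cong\h,\qquad H^-\cong\Hom_\Lambda(\h,\Lambda),\qquad\tH^-\cong\fH^\vee.
\end{equation}
If $p\mid\varphi(N)$, we use this only after inverting $p$.

Write the action on $\tH(1)$ in blocks $\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, with $b(g)\colon H^+\to H^-$ and $c(g)\colon\tH^-\to H^+$. Over $Q$, the representation $\rho$ has rank two, is irreducible on each component, and has determinant $\delta$. For $\ell\nmid Np$, the trace of $\mathrm{Fr}_\ell$ is $T^*(\ell)$. For $\ell\mid Np$, there is an unramified rank one quotient on which $\mathrm{Fr}_\ell$ acts by $T^*(\ell)$. The ideal $I$ is generated by the elements $T^*(\ell)-1-\delta(\mathrm{Fr}_\ell)$ and $T^*(\ell)-1$, respectively. On $H$, the entries $a,d$ lie in $\h$, since they are linear combinations of traces.

Let $B$ and $C$ be the $\h$-spans of the $b(g)$ and the $c(g)$. They are faithful modules. The map $\Upsilon$ is induced by $b$, and
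\[
\coker(\Upsilon)=H^-/(IH^-+B(H^+)).
\]
We take this as the definition if $p\mid\varphi(N)$.

\begin{lem}\label{BC}
If $p\nmid\varphi(N)$, then $BC=I$. In general, $(BC)_\p=I_\p$ for every prime $\p\supset I$ with $p\notin\p$.
\end{lem}
\begin{proof}
Modulo $I$ the trace is $1+\delta$. Hence $a\equiv1$ and $b(g)c(g')=a(gg')-a(g)a(g')\in I$.

Modulo $BC$, both $a$ and $d$ are characters. Since $\delta$ is residually non-trivial on $G_p$, the character $a$ is unramified at $p$ and $a(\mathrm{Fr}_p)=T^*(p)$. Its image is pro-$p$, so it factors through the $p$-part of $(\Z/N\Z)^\times$. In both cases this forces $a=1$ and $d=\delta$. It remains to treat $\ell\mid N$. Choose $t$ in the inertia group at $\ell$ with $\delta(t)\ne1$. Then $1-\delta(t)$ is invertible, and
\[
(1-\delta(t))T^*(\ell)=\operatorname{tr}\rho(t\mathrm{Fr}_\ell)-\delta(t)\operatorname{tr}\rho(\mathrm{Fr}_\ell)\equiv1-\delta(t).\qedhere
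\]
\end{proof}

\subsection{The proof of Theorem \ref{trace}}
Assume $p\nmid\varphi(N)$ and identify $H^+$ with $\h$. We use the following known facts.
\begin{enumerate}
\item[(a)] We have $\fH=\h\times_{\Lambda/\xi_\chi}\Lambda$, and the boundary map $\partial$ identifies $\tH^-/H^-$ with $\fH/\I=\Lambda$ \cite[\S3.2]{WWE1}.
\item[(b)] Let $\X'$ be the module $\X_{\chi^{-1}}^\#(1)$ of \cite{W2}. It has rank one and projective dimension at most one, and $\mathrm{Ext}^1_\Lambda(\X',\Lambda)\cong X_\theta$ \cite[\S2.2]{WWE2}.
\item[(c)] Pairing with cyclotomic units gives a map $\nu\colon\X'\to\Lambda$ whose cokernel has the same characteristic ideal as $X_\theta$ \cite[Lemma 6.1]{W2}.
\item[(d)] We have $C(H^-)\subset I$. The extension of $\tH/H$ by $H^+/IH^+$ defined by $c$ is $\nu$ modulo $\xi_\chi$ (\cite[Theorem 9.6.3]{FK}, \cite[\S6.2]{W2}). In particular, $C(\tH^-)$ and $\nu(\X')$ have the same image in $\Lambda/\xi_\chi$.
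\end{enumerate}

By (b), there is a resolution $0\to\Lambda^{s-1}\to\Lambda^s\to\X'\to0$ whose transpose presents $X_\theta$. The signed maximal minors define a map $\X'\to\Lambda$ with image $\Fitt_\Lambda(X_\theta)$. As $\X'$ has rank one, $\nu$ is a multiple of this map by an element of $\mathrm{Frac}(\Lambda)$. By (c), that element is a unit of $\Lambda$. Lemma \ref{BC} and (d) now give
\[
C(H^-)=I,\qquad C(\tH^-)=J:=I+\Fitt_\Lambda(X_\theta)\h.
\]

Let $C'\supset C$ be the module of maps $f\colon\tH^-\to\h$ with $f(H^-)\subset I$. Every $\fH$-linear map $\tH^-\to\Lambda$ kills $H^-$. So by (a), the maps $\tH^-\to\fH$ are the pairs $(f,\lambda\partial)$ with $f\in C'$, $\lambda\in\Lambda$ and $f\equiv\lambda\partial\bmod I$. Every $f\in C'$ occurs, and so does $(0,\xi_\chi\partial)$. Hence $\ft$ is the preimage of $J':=C'(\tH^-)\supset J$.

Since $\tH^-\otimes_\fH Q$ is free of rank one, the identity $f(v)v'=f(v')v$ holds in it for $f\in C'$, $v\in\tH^-$ and $v'\in H^-$. As $C(H^-)=C'(H^-)=I$, it follows that
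\[
JH^-=\I\tH^-=J'H^-.
\]
The first equality is the last assertion of the theorem. Since $H^-$ is faithful, the determinant trick shows that $J'$ is integral over $J$. If $\h$ is Gorenstein, then $H^-\cong\h$ and $J'=J$. \qed

\subsection{Arbitrary tame level}

\begin{prop}\label{plane}
Let $\theta$ be admissible, and suppose that $X_\theta$ and $X_{\omega^2\theta^{-1}}$ are finite. Then for each height one prime $\p\supset I_\fH$, the rings $\fH_\p$ and $\h_\p$ have embedding dimension at most $2$ and are Gorenstein. Moreover, $\coker(\Upsilon)$ is finite.
\end{prop}
\begin{proof}
We may compute $B$ using the eigenspaces of an element of $G_p$ on which $\delta$ is residually non-trivial, because lifts of idempotents are conjugate. Then $b(G_p)=0$. The module $B/\p B$ is spanned by the image of the homomorphism $b|_{G_{\Q_\infty}}$, which is unramified outside $N$. If $p\in\p$, it is therefore finite by Ferrero--Washington \cite{FW}. This contradicts the faithfulness of $B$. So the residue field $k$ of $\p$ is finite over $\Q_p$.

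By \cite[Theorem 1.5.5]{BC}, $\Hom(C,k)$ embeds in $H^1(G_S,k(\delta))$, and $\Hom(B,k)$ embeds in the group of classes in $H^1(G_S,k(\delta^{-1}))$ that vanish on $G_p$. The characters $\delta^{\pm1},\Theta,\kappa\delta$ have no local cohomology at $\ell\mid N$. By hypothesis, $H^1(G_S,k(\Theta))$ and $H^1(G_S,k(\kappa\delta))$ contain no non-zero class that is unramified at $p$.

Since $H^0(G_p,k(\Theta))=0$, duality gives $H^2(G_S,k(\delta))=0$. The Euler characteristic formula then gives $\dim H^1(G_S,k(\delta))=1$. Similarly,
\[
\dim\Hom(B,k)\le\dim H^2(G_S,k(\kappa\delta))=\dim H^1(G_S,k(\kappa\delta))\le1.
\]
The last inequality holds because this $H^1$ embeds in $H^1(G_p,k(\kappa\delta))/H^1_{\rm ur}$, which has dimension $1+\dim H^0(G_p,k(\delta^{-1}))=1$. Thus $B_\p$ and $C_\p$ are cyclic, and $I_\p$ is principal by Lemma \ref{BC}.

An ordinary Eisenstein family has trace $\alpha+\alpha^{-1}\delta$, where $\alpha$ has finite order, is unramified at $p$, and $T^*(p)=\alpha(p)$. If it passes through $\p$, then $\alpha=1$ by admissibility. Hence $\fH_\p$ embeds in $\h_\p\times(\fH/\I)_\p$, and $\I_\p\cong I_\p$ is principal. As $(\fH/\I)_\p$ is a discrete valuation ring, both embedding dimensions are at most $2$. A reduced one-dimensional local ring of embedding dimension at most $2$ is a hypersurface, so it is Gorenstein.

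By \eqref{ES}, $\tH^-_\p$ is now free of rank one. Its quotient by $H^-_\p$ is a non-zero torsion-free $(\fH/\I)_\p$-module, so $H^-_\p=\I\tH^-_\p$. By Lemma \ref{BC}, this is spanned by the images of the maps $b(g)c(g')$. Therefore $\coker(\Upsilon)_\p=0$ for every such $\p$.
\end{proof}

\section{A presentation of the Iwasawa module}

From now on $\theta$ is as in Theorem \ref{green}.

\subsection{Coordinates}
Fix a primitive $p$-th root of unity $\zeta$. Put $\sO=\Z_p[\theta,\zeta]$, $\pi=\zeta-1$, $\F=\sO/\pi$ and $q=|\F|$. Put $\Lambda=\sO[[T]]$ and $\Omega=\F[[T]]$. Let $\Theta\colon G_\Q\to\Lambda^\times$ be the tautological character for $\theta$, so that $\Theta(\gamma)=1+T$ for some $\gamma$ in the inertia group at $p$. A bar denotes reduction modulo $\pi$. Let $S_0=\{\ell\mid Np\}$.

Write $\psi=\prod\psi_\ell$, where $\psi_\ell=\zeta^{\lambda_\ell}$ has prime conductor $\ell\equiv1\bmod p$, and put $\lambda=\sum\lambda_\ell$. Let $e_\ell$ be the $p$-part of $(\ell-1)/p$. Call $\ell$ \emph{split} if $\theta(\ell)=1$. Let $K_e$ be the field cut out by $\theta$ and $\mu_{pe}$.

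For split $\ell$, choose a prime $\fl$ of $K_{e_\ell}$ above $\ell$. Then choose, depending only on $(\psi_\ell,\fl)$, a decomposition group $G_\ell$ at $\fl$, an inertia element $\tau_\ell$ with $\psi_\ell(\tau_\ell)=\zeta$, and $\sigma_\ell\in G_\ell$ with $\Theta(\sigma_\ell)=(1+T)^{e_\ell}$. At non-split $\ell$ and at $\ell\mid N$, the module $\F(\theta)$ has no local cohomology.

Let $S\supset S_0$ be a finite set whose other primes are congruent to $1$ modulo $p$. Let $R$ be a finite local $\sO$-algebra with residue field $\F$, and $\Psi\colon G_S\to R^\times$ a residually trivial character. Fix $g_0$ with $\theta(g_0)\ne1$. Let $\X_{S,\Psi}$ be the compact $R[[T]]$-module generated by symbols $[g]$, $g\in G_S$, subject to
\[
[gg']=[g]+\Theta\Psi(g)[g'],\qquad[g_0]=0.
\]
It represents the functor $M\mapsto H^1(G_S,M(\Theta\Psi))$, and its formation commutes with change of $R$.

\begin{lem}\label{basis}
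There are $g_1,\dots,g_{n_0}\in G_\Q$, depending only on $\theta$, such that $\X_{S,\Psi}$ is $R$-free on the $[g_i]$ and the $T^i[\tau_\ell]$, for $\ell\in S\setminus S_0$ split and $0\le i<e_\ell$.
\end{lem}
\begin{proof}
Let $G_S'\subset G_S$ be the subgroup fixing the cyclotomic $\Z_p$-extension. For a finite $R$-module $M$, Shapiro's lemma gives $\Hom_R(\X_{S,\Psi},M)=H^1(G'_S,M(\theta\Psi))$. Since $\theta$ is even, $H^1(G_S',\F(\theta))$ is finite and $H^2(G'_S,\F(\theta))=0$ (\cite{FW}, \cite[\S XI.3]{NSW}). The group $H^0$ vanishes too. So the functor is exact and $\X_{S,\Psi}$ is free of finite rank.

By the vanishing of $H^2$ for $S_0$ and the localization sequence, $H^1(G_S',\F(\theta))/H^1(G_{S_0}',\F(\theta))$ has one coordinate for each of the $e_\ell$ primes above each split $\ell$. These coordinates are the values at the elements $\gamma^i\tau_\ell\gamma^{-i}$. Choose the $[g_i]$ to be a basis when $S=S_0$ and $R=\F$, and apply Nakayama's lemma.
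\end{proof}

If $\theta|_{G_p}\ne1$, then $H^1(G_p,\F(\theta))$ is a line and $H^0=H^2=0$. In this case choose $h\in[G_p,G_p]$ on which a non-zero class does not vanish. If $\theta|_{G_p}=1$, choose instead a Frobenius lift $\phi$ with $\Theta(\phi)=1$. Then $\phi$ and $\gamma$ freely generate the maximal pro-$p$ quotient of $G_p$.

Take $S$ to be $S_0$ together with the primes ramified in $\psi$. The \emph{rows} are the indices $i\le n_0$ and the split primes. The \emph{columns} are the elements $T[g_i]$, the elements $[\sigma_\ell]$, and either $[h]$ or the pair $[\phi],[\gamma]$. Let $A_{ab}(\psi)\in\sO[T]$ be the coordinate of column $b$ in row $a$, for the basis of $\X_{S,\psi}$ above. If $a=\ell$, it is a polynomial of degree less than $e_\ell$.

Enlarging $S$ does not change these coordinates, since the projection kills the extra basis elements. In particular, $\bar A_{ab}$ depends only on the choices made at $a$ and $b$.

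\begin{lem}\label{diff}
Let $\eta_1,\dots,\eta_j\colon G_\Q\to\F_p$ be characters unramified at $S_0$ and at any primes indexing the row $a$ and column $b$. Then
\[
\sum_{J\subset\{1,\dots,j\}}(-1)^{j-|J|}A_{ab}\Big(\psi\prod_{i\in J}\zeta^{\eta_i}\Big)=\pi^jA^{(j)}_{ab}
\]
with $A^{(j)}_{ab}\in\sO[T]$. Moreover, $\bar A_{ab}^{(j)}$ is the coefficient of $\epsilon_1\cdots\epsilon_j$ in the corresponding coordinate for
\[
R_0=\F[\epsilon_1,\dots,\epsilon_j]/(\epsilon_i^2),\qquad\Psi_0=\prod_i(1+\epsilon_i\eta_i).
\]
\end{lem}
\begin{proof}
The ring $R=\sO[\epsilon_1,\dots,\epsilon_j]/(\epsilon_i^2-\pi\epsilon_i)$ embeds in $\sO^{2^j}$ by $\epsilon_i\mapsto0,\pi$. The character $\psi\prod(1+\epsilon_i(\zeta^{\eta_i}-1)/\pi)$ specializes to the $2^j$ twists and reduces to $\Psi_0$. The alternating sum of the specializations of an element of $R$ is $\pi^j$ times its top coefficient. Now apply Lemma \ref{basis} over $R$.
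\end{proof}

\subsection{A linear system}
A \emph{lattice} is a non-zero $\Lambda$-module $Y$ that is $\sO$-free of finite rank $d$. Let $\cU$ be the module of families $(u_a,w_b)$ in $Y$, indexed by the rows and columns, that satisfy
\begin{equation}\label{local}
w_i=Tu_i,\qquad\pi w_\ell=\big((1+T)^{e_\ell}\psi(\sigma_\ell)-1\big)u_\ell,
\end{equation}
and the following condition at $p$. If $\theta|_{G_p}\ne1$, it is $w_h=0$. Otherwise it is $Tw_\phi=(\psi(\phi)-1)w_\gamma$ if $\psi(\phi)\ne1$, and $w_\phi=0$ if $\psi(\phi)=1$. Define
\[
M\colon\cU\to\cW=Y^{\rm columns},\qquad M(u)_b=\sum_aA_{ab}u_a-w_b.
\]
The module $\cU$ is saturated, and $\operatorname{rank}\cW-\operatorname{rank}\cU=d$. Call $u$ \emph{generating} if the $u_a$ generate $\bY$ over $\Omega$. Let $N_j(Y)$ be the number of generating $u\in\cU/\pi^j$ with $Mu=0$. It depends only on $Y/\pi^{j+1}$.

\begin{lem}\label{exist}
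If $X_{\theta\psi}$ is infinite, then $Mu=0$ has a generating solution in $\cU$ for some lattice of rank at most $n_0+\sum e_\ell$.
\end{lem}
\begin{proof}
By \cite{FW}, $V=X_{\theta\psi}\otimes\Q$ is non-zero. By inflation-restriction, the map $X\to V$ extends to a cocycle $y\colon G_S\to V$ with $y(g_0)=0$. Let $Y$ be the image of $\X_{S,\psi}$, and take for $u_a,w_b$ the values of $y$.

At a split prime, $y|_{G_\ell}$ is a coboundary in $V$, because $\psi$ is ramified. This gives \eqref{local}. At $p$, the cocycle vanishes on $[G_p,G_p]$, which gives $y(h)=0$, respectively $Ty(\phi)=(\psi(\phi)-1)y(\gamma)$. Finally, $T$ is injective on $V$ by Leopoldt's conjecture for abelian fields, a theorem of Brumer.
\end{proof}

For $e$ a power of $p$, lifting and applying $((1+T)^e-1)/\pi$ defines a map $\beta_e\colon\bY[T^e]\to\bY/T^e\bY$. The $\ell$-component of $\bar\cU$ consists of the pairs $(u,w)$ with $u\in\bY[T^{e_\ell}]$ and $w\equiv(\beta_{e_\ell}+\lambda(\sigma_\ell))u$. So the equation in column $\ell$ amounts to
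\begin{equation}\label{col}
\sum_a\bar A_{a\ell}u_a=(\beta_{e_\ell}+\lambda(\sigma_\ell))u_\ell\quad\text{in }\bY/T^{e_\ell}\bY.
\end{equation}

The equations in the columns $T[g_i]$ say that the $u_a$ define an $\Omega$-linear map $\bar\X_{S,\psi}\to\bY$. Thus $\Sel:=\ker\bar M$ is a Selmer group in $H^1(G_S,\bY)$. Its local conditions satisfy
\begin{equation}\label{size}
|L_v|=|H^0(G_v,\bY)|\qquad(v\in S).
\end{equation}
Indeed, at a split prime the local cocycles correspond to the pairs $(y(\tau_\ell),y(\sigma_\ell))\in\bY[T^{e_\ell}]\times\bY$. Exactly $q^d$ of them are allowed, including all coboundaries. The same count holds at $p$ if $\theta|_{G_p}=1$. Otherwise evaluation at $h$ is injective on $H^1(G_p,\bY)$, by d\'evissage, and $L_p=0$.

Put $\Sel^*=(\coker\bar M)^\vee$, so that $|\Sel^*|=q^d|\Sel|$. A vector $x=(x_b)$ in $\bar\cW^\vee$ kills the image of the $\ell$-component of $\bar\cU$ exactly when $x_\ell$ kills $T^{e_\ell}\bY$ and
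\begin{equation}\label{row}
\sum_bx_b\circ\bar A_{\ell b}=x_\ell\circ(\beta_{e_\ell}+\lambda(\sigma_\ell))\quad\text{on }\bY[T^{e_\ell}].
\end{equation}

Finite $\Omega$-modules correspond to partitions. Let $n(\bY)$ be the number of distinct parts.

\begin{lem}\label{orbit}
Let $\psi$ be random, let $\cE$ be an event, and fix $j\geq1$ and a finite $\Omega$-module $\bY$. The probability that $\cE$ occurs and that some lattice lifting $\bY$ has a generating solution is at most $2^{n(\bY)}\max_Y\E(1_\cE N_j(Y))$, where $Y$ runs over the lifts of $\bY$.
\end{lem}
\begin{proof}
The group $\Gamma=\mathrm{GL}_d(\sO/\pi^{j+1})$ acts on the pairs consisting of a matrix for $T$ modulo $\pi^{j+1}$, of type $\bY$, and a generating solution modulo $\pi^j$. The stabilizer of a pair is $1+\pi^j\mathrm{End}_\Omega(\bY)$. So if there is one pair, there are at least $|\Gamma|/|\mathrm{End}\,\bY|$. There are $|\Gamma|/|\mathrm{Aut}\,\bY|$ matrices. Finally, $|\mathrm{End}\,\bY|/|\mathrm{Aut}\,\bY|\le2^{n(\bY)}$, because $\prod_{i\ge1}(1-q^{-i})>1/2$.
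\end{proof}

\section{Equidistribution}

\subsection{Boxes}
Put $L=\log\log Z$, $z=\exp(L^{100})$ and $D=\lfloor\frac1{20}\log_qL\rfloor$. Let $e_*$ be the power of $p$ in $[L^{0.1},pL^{0.1})$. Cut $(z,\infty)$ into intervals whose endpoints have ratio $1+L^{-2}$.

A \emph{box} is a set of characters obtained as follows. We fix the factors $\psi_\ell$ with $\ell\le z$ or $\ell$ non-split. For each other prime we fix only its interval and the number $e_\ell$. We call these remaining slots \emph{positions}, and order them by their intervals. Let $z_a$ be the upper endpoint at position $a$, and call $a$ \emph{deep} if $e_a=e_*$.

Let $S_1$ consist of $S_0$ and the split primes $\ell\le z$ of the box. Let $\cG_e$ be the Galois group of the maximal elementary abelian $p$-extension of $K_e$ unramified outside $S_1$. If the intervals are distinct, we sample a box by choosing the pairs $(\psi_\ell,\fl)$ uniformly and independently at the positions. If $e_a\le L^{1.1}$, the Siegel--Walfisz theorem gives at least $z_ae^{-2L}$ equally likely primes at $a$.

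\begin{lem}\label{box}
All but a proportion $O(L^{-1/200})$ of $\Psi(Z)$ is covered by boxes contained in $\Psi(Z)$ that have the following properties.
\begin{enumerate}
\item There are at most $2L$ primes, and the positions have distinct intervals. Also $\sum e_\ell\le L^{1.1}$ and $\sum_{\ell\le z}e_\ell\le L^{0.01}$.
\item The number $m$ of deep positions is at least $L^{0.8}$.
\item At each position $a$, the Frobenius of $\fl$ in $\cG_{e_a}$ is uniform among the elements that are non-trivial on $K_{pe_a}$, up to total variation $\exp(-L^9)$.
\end{enumerate}
\end{lem}
\begin{proof}
The counting series is $\prod(1+(p-1)\ell^{-s})$, over $\ell\equiv1\bmod p$ outside $S_0$. Comparison with $\zeta_{\Q(\mu_p)}(s)$ gives $|\Psi(Z)|=cZ(1+O(1/\log Z))$ with $c>0$. Hence a given prime $\ell$ divides the conductor with probability $O(1/\ell)$, and two given primes do so with probability $O(1/\ell\ell')$. Two primes therefore share an interval with probability $O(1/L)$.

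The Brun--Titchmarsh inequality gives $\sum_{\ell\le y,\,e_\ell\ge e}1/\ell\ll(\log\log y)/e$. So some $e_\ell$ exceeds $L^2$ with probability $O(1/L)$. Without such primes, the two sums in (1) have means $O(L\log L)$ and $O(\log^2L)$, and we apply Markov's inequality.

Let $P$ be a set of eligible primes up to $Z$, let $\omega_P$ count those dividing the conductor, and put $\mu_P=(p-1)\sum_P1/\ell$. The upper bound for sums of multiplicative functions \cite[Theorem 01]{HT} gives $\E\,t^{\omega_P}\ll\exp((t-1)\mu_P)$ for $t=\frac12,2$. For all primes, $\mu_P=L+O(1)$. For the split primes $\ell>z$ with $e_\ell=e_*$, we have $\mu_P\gg L^{0.9}$. This gives the rest of (1), and (2). Conductors in a box now vary by a factor $1+O(1/L)$, so we may discard the boxes that cross $Z$.

For (3), take $e\le L^{1.1}$. Consider the characters of $G_{K_e}$ of order $p$ ramified above at most $3L$ primes, all at most $z$. Call one exceptional if, for some interval with endpoint $z'\le2Z$, its sum over the degree one primes with norm in that interval exceeds $z'\exp(-L^{10})$ in absolute value. By Lemma \ref{sieve}, there are at most $\exp(L^{16})$ exceptional characters in all. By Lemma \ref{cheb}, each is ramified above a prime larger than $\exp(L^{20})$. Choose one such prime for each, and discard the conductors divisible by a chosen prime. These form a negligible proportion. In the remaining boxes no character of $\cG_e$ is exceptional. Since $|\cG_e|\le\exp(L^3)$ by Kummer theory, Fourier inversion gives (3).
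\end{proof}

We fix such a box for the rest of the paper.

\subsection{Pairs of positions}
Let $a\ne b$ be positions and $e=\min(e_a,e_b)$. Take $j$ further positions, $0\le j\le D$, below both. At the $i$-th of them fix two values with different primes $\ell_i,\ell'_i$, and put $\eta_i=\lambda_{\ell_i'}-\lambda_{\ell_i}$. Lemma \ref{diff} defines $\bar A_{ab}^{(j)}$ as a function of the values at $a$ and $b$. We denote these values by $a$ and $b$ as well.

\begin{lem}\label{bilinear}
Let $\Phi,\Phi'\in(\Omega/T^e\oplus\F_p)^\vee$, not both zero. Let $\alpha,\alpha'$ be functions bounded by $1$ and supported on the values for which every $\eta_i(\sigma)$ is zero. Then
\[
\Big|\E\,\alpha(a)\alpha'(b)\,\mathbf e\Big(\Phi\big(\bar A^{(j)}_{ab},\lambda_a(\sigma_b)\big)+\Phi'\big(\bar A^{(j)}_{ba},\lambda_b(\sigma_a)\big)\Big)\Big|\le\exp(-L^9).
\]
\end{lem}
\begin{proof}
By symmetry assume $z_a>z_b$. Put $\Sigma=S_0\cup\{\ell_i,\ell'_i\}_i$ and
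\[
\cM=(R_0[T]/T^e)(\Theta\Psi_0)\oplus\F_p.
\]
This is an even Galois module. The $\eta_i$ are independently ramified and $\theta\ne1$, so $m_0=(1,1)$ generates it over $\F_p[G_\Q]$. View $\Phi$ and $\Phi'$ as characters of $\cM$, through the coefficient of $\epsilon_1\cdots\epsilon_j$. The field $K$ cut out by $\cM$ and $\mu_p$ is abelian of degree at most $L^2$. The primes in the supports of $\alpha$ and $\alpha'$ split completely in $K$.

Let $y_a\colon\X_{\Sigma\cup\{a\},\Psi_0}\to R_0[T]/T^e$ be the coordinate in row $a$. Define the \emph{type} of the value $a$ to consist of:
\begin{itemize}
\item the elements $y_a(Tv)$, for basis vectors $v$ outside row $a$;
\item the map $y\mapsto y(\sigma_a)$ on $H^1(G_\Sigma,\cM)$;
\item the exponent in $\F_p^\times$ that expresses $\sigma_a$ as a power of Frobenius;
\item the isomorphism $\iota\colon\mu_p\to\frac1p\Z/\Z$ for which $\langle y,x\rangle_a=\iota(x(\sigma_a)(y(\tau_a)))$ whenever $x$ is unramified.
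\end{itemize}
Define types for $b$ in the same way. There are at most $\exp(L^3)$ types. Restrict $a$ and $b$ to one type each, with base points $a_0$ and $b_0$. We may ignore the values having the same prime as a base point.

The map $y_a-y_{a_0}$ commutes with $T$. Outside the rows $a,a_0$ this holds because the types agree. In those rows it holds because $T^{e_a}$ kills $[\tau_a]$ and $[\tau_{a_0}]$. Therefore $\tilde y_a=(y_a-y_{a_0},\lambda_a-\lambda_{a_0})$ is a cocycle of $G_{\Sigma\cup\{a,a_0\}}$ in $\cM$. It takes the values $m_0$ and $-m_0$ at $\tau_a$ and $\tau_{a_0}$. Define $\tilde y_b$ likewise. Up to functions of one variable, the phase in the lemma is
\[
\Phi(\tilde y_a(\sigma_b))+\Phi'(\tilde y_b(\sigma_a)).
\]

The functional $y\mapsto\Phi(y(\sigma_b))-\Phi(y(\sigma_{b_0}))$ vanishes on $H^1(G_\Sigma,\cM)$. Poitou--Tate duality thus gives $x_b\in H^1(G_{\Sigma\cup\{b,b_0\}},\cM^*)$, locally trivial on $\Sigma$, whose pairings with unramified classes at $b$ and $b_0$ are the two terms of this functional. Global reciprocity for $\tilde y_a\cup x_b$ reads
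\[
\Phi(\tilde y_a(\sigma_b))-\Phi(\tilde y_a(\sigma_{b_0}))+\iota(x_b(\sigma_a)(m_0))-\iota(x_b(\sigma_{a_0})(m_0))=0.
\]
So, up to functions of one variable, the phase is $\chi_b(\sigma_a)$, where $\chi_b$ is the character of $G_K$ given by
\[
\chi_b(g)=\Phi'(\tilde y_b(g))-\iota(x_b(g)(m_0)).
\]
As $m_0$ generates $\cM$, the first term is ramified above $b$ if $\Phi'\ne0$, and the second is if $\Phi\ne0$. Complex conjugation acts on the two terms with opposite signs. Hence $\chi_b$ is ramified above $b$, and different primes $b$ give different characters.

By Lemma \ref{sieve}, the average over $a$ is at most $\exp(2L-L^{10})$, except for at most $\exp(L^{15})$ primes $b$. Each prime has probability at most $\exp(-L^{99})$. Summing over pairs of types proves the lemma.
\end{proof}

By \emph{single data} we mean the following quantities, each of which depends on at most one position. They are the $\bar A_{ab}$ and $\lambda_a(\sigma_b)$ for which $a,b$ are not two distinct positions, together with the values $\lambda_\ell(\phi)$ when $\phi$ is defined. Jointly they take at most $\exp(L^3)$ values.

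\begin{cor}\label{indep}
Up to total variation $\exp(-L^8)$, the variables $\bar A_{ab}\bmod T^{\min(e_a,e_b)}$ and $\lambda_a(\sigma_b)$, for distinct positions $a,b$, are uniform, independent, and independent of the single data.
\end{cor}
\begin{proof}
Multiply a non-trivial character of these variables by the indicator of a value of the single data. Choose a pair $\{a,b\}$ on which the character is non-trivial, fix the other positions, and apply Lemma \ref{bilinear} with $j=0$. There are at most $\exp(L^3)$ characters, so Fourier inversion finishes the proof.
\end{proof}

\section{Solutions modulo $\pi$}

All counts in this section are at most $\exp(L^3)$. We may therefore treat the distributions in Lemma \ref{box}(3) and Corollary \ref{indep} as exact, at a cost of $O(\exp(-L^7))$.

\subsection{The first moment}

\begin{prop}\label{first}
Let $Y$ have rank $d\le2L^{1.1}$, and put $Y_*=\bY[T^{e_*}]$. Then
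\[
\E N_1(Y)\le|Y_*|^{-1/2}+\exp(-L^{0.7}).
\]
If $d\le D$, the solutions whose coordinates at the positions fail to generate $\bY$ contribute at most $\exp(-L^{0.7})$.
\end{prop}
\begin{proof}
Fix the coordinates at the positions, $u\in U=\prod_a\bY[T^{e_a}]$. Put
\[
Y'=\sum_a\Omega u_a,\qquad Y'_b=\sum_{a\ne b}\Omega u_a,\qquad Y^\circ=\bigcap_bY'_b,\qquad Y''=\bY/Y'.
\]
Let $\mathcal S$ be the set of generating classes $y$ with these coordinates that satisfy the local conditions on $S_1$, and satisfy \eqref{col} modulo $Y'$ at the positions. As a set of coordinate vectors, $\mathcal S$ depends only on the single data. The image $y''$ of $y$ in $H^1(G_{S_1},Y'')$ generates $Y''$. So by Lemma \ref{basis} we may assume $\dim Y''\ll L^{0.01}$. D\'evissage and the Greenberg--Wiles formula then give
\[
\mathfrak n:=|H^1(G_{S_1},Y'')|\cdot|H^1(G_{S_1},Y''^*)|\le\exp(O(L^{0.02})).
\]

We first bound $\E|\mathcal S|$. Decompose each $\cG_{e_a}$ under $\Gal(K_1/\Q)$. The representations over $\F_p$ attached to $\theta$ and $\omega\theta^{-1}$ are distinct from each other and from $1$ and $\omega$. Condition on all the other components of each Frobenius, and on the exponent expressing $\psi_\ell$ as a power of the residue symbol at $\fl$. This fixes $\psi(v)$ for $v\in S_1$, hence the $L_v$. It also fixes the isomorphisms $\iota$ and the exponents relating $\sigma_a$ to Frobenius. The $\theta$- and $\omega\theta^{-1}$-components of the $\sigma_a$ remain uniform and independent.

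Fix local classes $(y_v)\in\prod_{S_1}L_v$. If they come from $y$, then
\[
\sum_{v\in S_1}\langle y_v,x\rangle+\sum_a\iota_a(x(\sigma_a)(u_a))=0\qquad\text{for all }x\in H^1(G_{S_1},\bY^*).
\]
The second sum involves only the $\omega\theta^{-1}$-components. It is uniform unless $x$ dies in every $H^1(G_{S_1},(\Omega u_a)^*)$, that is, unless $x\in H^1(G_{S_1},Y''^*)$. So the displayed condition has probability at most $|H^1(G_{S_1},Y''^*)|/|H^1(G_{S_1},\bY^*)|$. Independently, for fixed generating $y''$, the values $y''(\sigma_a)\in Y''/T^{e_a}Y''$ are uniform. Finally, $(y_v)$ and $u$ determine $y$ up to a class of $G_{S_1}$ that is locally trivial on $S_1$. Sum over $(y_v)$ and $y''$, and use \eqref{size} and the Greenberg--Wiles formula, in which the real place contributes $q^{-d}$. This gives
\[
\E|\mathcal S|\le\mathfrak n\,q^{-d}\prod_a|Y''/T^{e_a}Y''|^{-1}.
\]

Next condition on the single data and fix an element of $\mathcal S$. By Corollary \ref{indep}, the random part of \eqref{col} at position $b$ is uniform on the image of $Y'_b+\F_pu_b$ in $\bY/T^{e_b}\bY$. These parts are independent as $b$ varies. Since $|\bY/T^e\bY|=|\bY[T^e]|$, the contribution of $u$ to $\E N_1$ is at most
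\[
|U|^{-1}\mathfrak n\,q^{-d}\prod_b[Y':Y'_b+\F_pu_b].
\]
Let $r$ be the number of $b$ with $Y'_b\ne Y'$. We have $Y'/Y^\circ\cong\bigoplus_bY'/Y'_b$, since $u_b$ generates the $b$-th summand and dies in the others. The bound therefore equals
\begin{equation}\label{contribution}
|U|^{-1}\mathfrak n\,|Y''|^{-1}|Y^\circ|^{-1}p^{-r}.
\end{equation}

Let $g=\dim\bY/T\bY$, so that $g\le\dim Y''+\dim Y^\circ+r$. If $g\ge m/2$, the sum of \eqref{contribution} over $u$ is at most $\exp(O(L^{0.02}))p^{-m/2}$, which suffices.

Suppose that $g<m/2$; this includes the case $d\le D$. The deep coordinates range over $Y_*$, which has $g$ generators. Outside a proportion $mq^{g+1-m}$ of $U$, any $m-1$ of them generate $Y_*$, so that $Y_*\subset Y^\circ$. The exceptional $u$ contribute at most $\exp(-L^{0.75})$. If $Y_*=\bY$, the other $u$ have $\mathfrak n=1$ and contribute at most $q^{-d}$. If $Y_*\ne\bY$, then $|Y_*|\ge q^{e_*}$, and they contribute at most $\exp(O(L^{0.02}))|Y_*|^{-1}\le|Y_*|^{-1/2}$.
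\end{proof}

\subsection{The shape of solutions}
Let $\cE$ be the following event. For every lattice of rank at most $D$, every generating $u\in\Sel$ and every non-zero $x\in\Sel^*$, there are positions $a\ne b$ with $x_b(u_a)\ne0$, and $D$ positions $c$ below both with $u_c=0$ and $x_c=0$.

\begin{prop}\label{shape}
The event $\cE$ fails with probability $O(1/L)$.
\end{prop}
\begin{proof}
There are $\exp(O(\log^2L))$ possibilities for $Y/\pi^2$. So we may fix $Y$ and discard events of probability $O(\exp(-L^{0.01}))$.

By Proposition \ref{first}, we may assume that every generating solution generates at the positions, and that $0<N_1(Y)\le\exp(L^{0.01})$. The determinant of $d$ suitable vectors $T^iu_a$ is a non-zero polynomial function of degree $d$ on $\Sel$. Such a function is non-zero on a proportion at least $q^{-d}$ of the space. Hence
\begin{equation}\label{small}
|\Sel^*|\le q^{2d}\exp(L^{0.01}).
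\end{equation}

We next exclude non-zero $x$ that vanish at all positions. Delete from $\bar M$ the columns at the positions. The kernel becomes the Selmer group relaxed at the positions, extended by $\prod_aT^{e_a}\bY$. By the Greenberg--Wiles formula, its order is $q^{d(s-1)}$ times that of the dual Selmer group, where $s$ is the number of positions. Counting dimensions, the cokernel has the same order as this dual Selmer group. Its elements are classes in $H^1(G_{S_1},\bY^*)$ that vanish at every deep $\sigma_a$. By Lemma \ref{box}(3), a non-zero one exists with probability at most $|H^1(G_{S_1},\bY^*)|p^{-m}$, which is negligible.

Thus the coordinates of $x$ at the positions generate a submodule $V\ne0$ of $\bY^\vee$. For a position $c$, let $V_c$ be the image of $V$ in $\bY[T^{e_c}]^\vee$. Put
\[
V'_c=\{v\in V[T^{e_c}]:v\circ\beta_{e_c}\in V_c\},\qquad\mathcal T(V)=\prod_c|V_c'|/|V_c|.
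\]
Consider the vectors supported at the positions with $x_c\in V_c'$. For them, \eqref{row} at $c$ is an equation in $V_c$. The other components of $\bar\cU$ have total order at most $\exp(L^{0.02})$. Hence $|\Sel^*|\ge\mathcal T(V)\exp(-L^{0.02})$. By \eqref{small}, we need only consider $V$ with $\mathcal T(V)\le\exp(L^{0.03})$.

Condition on the single data. Fix $V$ and the coordinates of $u$ and $x$ away from the positions; there are at most $\exp(L^{0.03})$ choices. The candidates for the other coordinates form a product set: $u_c$ lies in $\bY[T^{e_c}]$, and \eqref{row} confines $x_c$ to a coset of $V_c'$.

For a candidate that generates $\bY$ and $V$, choose a set $P$ of at most $2d$ positions at which it already does so. Condition on all the variables of Corollary \ref{indep} except the $\bar A_{ac}$ and $\bar A_{ca}$ with $a\in P$ and $c\notin P$. The equations \eqref{col} and \eqref{row} at the positions $c\notin P$ are then independent. Their probabilities are at most $|\bY[T^{e_c}]|^{-1}$ and $|V_c|^{-1}$. So the expected number of pairs $(u,x)$ violating $\cE$ is at most $\exp(O(L^{0.03}))$ times the proportion of candidates violating it.

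Since $e_*\ge2d$ and $p\in\pi^2\sO$, we have $\beta_{e_*}=0$. At deep positions, $(u_c,x_c)$ therefore ranges over all of $\bY\times V$, a set of size at most $L^{0.1}$. By Chernoff's bound, all but a proportion $\exp(-L^{0.6})$ of the candidates take each value at least $D$ times in both the lower and the upper half of the deep positions. These candidates satisfy the condition in $\cE$.
\end{proof}

\section{Higher congruences}

\subsection{Lifting solutions}

\begin{prop}\label{lift}
If $Y$ has rank $d\le D$ and $1\le j<D$, then
\[
\E(1_\cE N_{j+1}(Y))=q^{-d}\,\E(1_\cE N_j(Y))+O(\exp(-L^7)).
\]
\end{prop}
\begin{proof}
Partition the box according to the values of all $\bar A_{ab}$, all $\lambda_\ell(\sigma_{\ell'})$ and all $\lambda_\ell(\phi)$. There are at most $\exp(L^3)$ parts. Each determines $\cU$, $\bar M$ and whether $\cE$ holds. The indicator $g$ of a part is a product of functions of at most two positions. On a part where $\cE$ holds, write
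\[
N_{j+1}=\frac1{|\cW/\pi^{j+1}|}\sum_u\sum_x\mathbf e(x(Mu)).
\]
Here $x$ runs over $(\cW/\pi^{j+1})^\vee$, and $u\in\cU/\pi^{j+1}$ runs over the lifts of generating elements of $\Sel$. Put $\bar x(w)=x(\pi^jw)$. The terms with $\bar x=0$ sum to $q^{-d}N_j$. The terms with $\bar x\notin\Sel^*$ cancel over each coset of $\pi^j\cU$. There are at most $\exp(L^2)$ other pairs $(u,x)$. So it suffices to show, for each of them, that
\begin{equation}\label{goal}
|\E\,g\,\mathbf e(x(Mu))|\le\exp(-L^8).
\end{equation}

Choose positions $a,b,c_1,\dots,c_j$ for $(\bar u,\bar x)$ as in the definition of $\cE$, and fix the values at all other positions. Let $F$ be the product of
\[
\mathbf e\Big(\sum_{a',b'}x_{b'}(A_{a'b'}u_{a'})\Big)
\]
and the indicator that all $\lambda_{c_i}(\sigma_a)$ and $\lambda_{c_i}(\sigma_b)$ take their prescribed values. It is a function of $j+2\ge3$ variables, and each factor of $g$ omits one of them. Apply the Cauchy--Schwarz inequality once in each variable. This bounds $|\E\,gF|^{2^{j+2}}$ by the mean of the alternating product of $F$ and its conjugate over a cube, formed by two independent values at each position. Cubes with a repeated prime have negligible probability.

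We apply Lemma \ref{diff} to each entry $A_{a'b'}$, taking differences at those of our $j+2$ positions that are not in $\{a',b'\}$. If there are at least $j+1$ of them, the difference is divisible by $\pi^{j+1}$ and contributes nothing. Otherwise $a'$ and $b'$ are two distinct positions of the cube, and the difference contributes $\bar x_{b'}(\bar A^{(j)}_{a'b'}\bar u_{a'})$. This is zero if $a'$ or $b'$ is one of the $c_i$. What remains is the alternating sum of
\[
\bar x_b(\bar A^{(j)}_{ab}\bar u_a)+\bar x_a(\bar A^{(j)}_{ba}\bar u_b)
\]
over the two values of $a$ and the two values of $b$.

The character $f\mapsto\bar x_b(f\bar u_a)$ of $\Omega$ is non-zero. Both it and its counterpart with $a,b$ exchanged factor through $\Omega/T^{\min(e_a,e_b)}$. The indicators force $\eta_i(\sigma_a)=\eta_i(\sigma_b)=0$. Fix everything but one value of $a$ and one value of $b$, and apply Lemma \ref{bilinear}. The mean over cubes is at most $2\exp(-L^9)$. Since $2^{j+2}\le4L^{1/20}$, this proves \eqref{goal}.
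\end{proof}

\subsection{The proof of Theorem \ref{green}}
By Lemma \ref{box}, it suffices to bound the probability that $X_{\theta\psi}$ is infinite in our box. When it is, Lemma \ref{exist} gives a lattice of rank $d\le2L^{1.1}$ with a generating solution. We sum Lemma \ref{orbit} over the possible $\bY$. Note that the sum of $2^{n(\bY)}$ over the partitions of size at most $s$ is $\exp(O(\sqrt s))$.

For $d>D$, take $j=1$ and the certain event. Here $|Y_*|\ge q^D$. By Proposition \ref{first}, the total is at most
\[
\exp(O(L^{0.55})-L^{0.7})+q^{-D/4}\prod_{n\le2L^{1.1}}\Big(1+2\sum_{i\ge1}q^{-i\min(n,e_*)/4}\Big).
\]
The product is bounded, so this is $O(L^{-1/80})$.

For $d\le D$, take $j=D$ and the event $\cE$. Propositions \ref{first} and \ref{lift} give $\E(1_\cE N_D(Y))\ll q^{-D}$. The total is $\exp(O(\sqrt D))q^{-D}=O(L^{-1/80})$. Finally, $\cE$ fails with probability $O(1/L)$, by Proposition \ref{shape}. \qed

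\subsection{The proof of Theorem \ref{main}}
Both $\theta$ and $\omega^2\theta^{-1}$ satisfy the hypotheses of Theorem \ref{green}, and $\psi\mapsto\psi^{-1}$ permutes $\Psi(Z)$. So, outside a set of the stated size, both $X_{\theta\psi}$ and $X_{\omega^2(\theta\psi)^{-1}}$ are finite. This gives condition (3). Proposition \ref{plane}, applied to $\theta\psi$, gives the other assertions. \qed

\appendix
\section{Some analytic number theory}

We record two standard estimates with the uniformity that we need. Throughout, $z\le z'\le2Z$.

\begin{lem}\label{sieve}
Let $K$ be an abelian field of degree $n\le L^2$, ramified at no more than $3L$ primes, all at most $z'$. Let $|\alpha_\fl|\le1$ for the degree one primes $\fl$ of norm at most $z'$. Consider the characters of $G_K$ of order $p$ that are ramified above at most $3L$ primes, all at most $z'$. At most $\exp(L^{15})$ of them satisfy
\[
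\Big|\sum\alpha_\fl\chi(\fl)\Big|>z'\exp(-L^{10}).
\]
\end{lem}
\begin{proof}
Suppose $\mathcal F$ is a set of $\lceil\exp(L^{15})\rceil$ such characters. Put $t=\lceil L^4\rceil$ and $y=z'^{\,t}$. The $t$-th power of the sum is $\sum_{N\mathfrak a\le y}\beta_{\mathfrak a}\chi(\mathfrak a)$, with $\sum|\beta_{\mathfrak a}|^2\le(tn)^ty$. The Hal\'asz--Montgomery inequality gives
\[
|\mathcal F|\,y^2\exp(-2tL^{10})\ll(tn)^ty\max_{\chi\in\mathcal F}\sum_{\chi'\in\mathcal F}\Big|\sum_{\mathfrak a}\chi(\mathfrak a)\overline{\chi'(\mathfrak a)}e^{-N\mathfrak a/y}\Big|.
\]
The diagonal term is $\ll y\,\zeta_K(1+1/\log y)\le y(1+\log y)^n$. For $\chi\ne\chi'$, the discriminant, the conductor and the omitted Euler factors are all $z'^{\,O(nL)}$. Mellin inversion and the convexity bound for Hecke $L$-functions show that such a term is at most $y^{1/2}z'^{\,O(nL)}\le y^{2/3}$. Since $|\mathcal F|\le y^{1/3}$, we obtain $|\mathcal F|\le\exp(3L^{14})$, a contradiction.
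\end{proof}

\begin{lem}\label{cheb}
Let $e\le L^{1.1}$. Let $\chi$ be a character of $G_{K_e}$ of order $p$ that is ramified above at most $3L$ primes, all at most $\exp(L^{20})$. Then the sum of $\chi$ over the degree one primes with norm in any subinterval of $[z,z']$ has absolute value at most $z'\exp(-L^{10})$.
\end{lem}
\begin{proof}
The field $K'$ cut out by $\chi$ has degree $n'\le L^2$, and $\log|d_{K'}|\le L^{24}$. For $\log y\ge10n'\log^2|d_{K'}|$, the Chebotarev theorem of \cite[Theorem 1.3]{LO} has error term
\[
O\big(y^{\beta}+y\exp(-c\sqrt{\log y/n'})\big),
\]
where $\beta$ is a possible simple real zero of $\zeta_{K'}$. The non-real characters in the factorization of $\zeta_{K'}$ occur in conjugate pairs. So $\beta$ is a zero of the $L$-function of a real Dirichlet character of $K_e$. Such a character belongs to the fixed field $K_1$, so $\beta$ is bounded away from $1$. The lemma follows, since $\log y\ge L^{100}$.
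\end{proof}

\begin{thebibliography}{WWE2}
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BDP]{BDP} A. Betina, M. Dimitrov and A. Pozzi, \emph{On the failure of Gorensteinness at weight 1 Eisenstein points of the eigencurve}, Amer. J. Math. 144 (2022).
\bibitem[FW]{FW} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979).
\bibitem[FoK]{FoK} \'E. Fouvry and J. Kl\"uners, \emph{On the 4-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007).
\bibitem[FK]{FK} T. Fukaya and K. Kato, \emph{On conjectures of Sharifi}, Kyoto J. Math. 64 (2024). Numbering as in the 2012 preprint.
\bibitem[HT]{HT} R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem[HP]{HP} G. Harder and R. Pink, \emph{Modular konstruierte unverzweigte abelsche $p$-Erweiterungen von $\Q(\zeta_p)$ und die Struktur ihrer Galoisgruppen}, Math. Nachr. 159 (1992).
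\bibitem[KP]{KP} P. Koymans and C. Pagano, \emph{On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields}, J. Eur. Math. Soc. 24 (2022).
\bibitem[Ku]{Ku} M. Kurihara, \emph{Ideal class groups of cyclotomic fields and modular forms of level 1}, J. Number Theory 45 (1993).
\bibitem[LO]{LO} J. Lagarias and A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[O1]{O1} M. Ohta, \emph{Ordinary $p$-adic \'etale cohomology groups attached to towers of elliptic modular curves II}, Math. Ann. 318 (2000).
\bibitem[O2]{O2} M. Ohta, \emph{$\mu$-type subgroups of $J_1(N)$ and application to cyclotomic fields}, J. Math. Soc. Japan 72 (2020).
\bibitem[OS]{OS} M. Ozaki and Y. Saito, \emph{An infinite family of cyclic fields of degree $p$ with $\lambda_p=\mu_p=0$}, arXiv:2612.25864.
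\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem[W1]{W1} P. Wake, \emph{Hecke algebras associated to $\Lambda$-adic modular forms}, J. Reine Angew. Math. 700 (2015).
\bibitem[W2]{W2} P. Wake, \emph{Eisenstein Hecke algebras and conjectures in Iwasawa theory}, Algebra Number Theory 9 (2015).
\bibitem[WWE1]{WWE1} P. Wake and C. Wang-Erickson, \emph{Pseudo-modularity and Iwasawa theory}, Amer. J. Math. 140 (2018).
\bibitem[WWE2]{WWE2} P. Wake and C. Wang-Erickson, \emph{Ordinary pseudorepresentations and modular forms}, Proc. Amer. Math. Soc. Ser. B 4 (2017).
\end{thebibliography}

\end{document}
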